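# The Erdős–Nešetřil problem on induced matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1985 Erdős and Nešetřil asked for the maximum number of edges in a graph of maximum degree $\Delta$ with no induced matching of size $t+1$. We prove that the answer is $t(\Delta^2+\lfloor\Delta/2\rfloor^2)$ for all $\Delta$ and $t$, and we determine the extremal graphs. We also prove a sharp weighted version. The proofs are elementary and self-contained, and they give a polynomial-time algorithm.

## 1. Introduction

Graphs are finite and simple. We write $n(G)$ and $m(G)$ for the numbers of vertices and edges of $G$, and $n_i(G)$ for the number of vertices of degree $i$. A matching is *induced* if no edge of $G$ joins two of its edges. Let $\nu(G)$ and $\nu_s(G)$ be the maximum sizes of a matching and of an induced matching.

A *blow-up of $C_5$* consists of five disjoint nonempty independent sets $V_0,\dots,V_4$, with all edges between $V_i$ and $V_{i+1}$ (indices modulo 5) and no others. For $\Delta\ge2$ and $k=\lfloor\Delta/2\rfloor$, let $B_\Delta$ be the blow-up with part sizes $k,k,\Delta-k,\Delta-k,k$. It has maximum degree $\Delta$ and induced matching number 1, and its number of edges is
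$$F(\Delta)=\Delta^2+\lfloor\Delta/2\rfloor^2=\begin{cases}5\Delta^2/4&\text{if $\Delta$ is even,}\\ (5\Delta^2-2\Delta+1)/4&\text{if $\Delta$ is odd.}\end{cases}$$

In 1985 Erdős and Nešetřil posed two problems about graphs of maximum degree $\Delta$ (see [5]). The first asks for the maximum number of edges when $\nu_s(G)\le t$. Faudree, Gyárfás, Schelp and Tuza [5] suggested the answer $\frac54\Delta^2t$ for even $\Delta$. The second concerns the strong chromatic index $\chi'_s(G)$, the least number of induced matchings that partition $E(G)$. Here the conjecture is $\chi'_s(G)\le F(\Delta)$, which would imply $m(G)\le F(\Delta)\nu_s(G)$.

We solve the first problem completely. We do not prove the colouring conjecture.

### Previous results

The inequality $m(G)\le F(\Delta)\nu_s(G)$ was known in these cases:

- $\nu_s(G)=1$, by Chung, Gyárfás, Tuza and Trotter [4];
- $\Delta\le3$, by the colouring theorem of Andersen [1] and of Horák, He and Trotter [9];
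- $\Delta=4$, by Joos and Nguyen [10].

For bipartite graphs, $m(G)\le\Delta^2\nu_s(G)$ was proved in [5].

For general graphs, Gotthilf and Lewenstein [7] proved $m(G)\le\frac12(3\Delta^2-\Delta)\nu_s(G)$; see also [6]. For sufficiently large $\Delta$, a recent preprint of Wang [13] gives $\chi'_s(G)\le1.3332\Delta^2$, and hence $m(G)\le1.3332\Delta^2\nu_s(G)$. To our knowledge these are the best general bounds.

Lu, Qiao, Ying and Song [12] recently extended [4] in a different direction. Using flag algebras, they show that a set of edges, no two of which form an induced matching, has size at most $F(\Delta)$.

### New results

**Theorem 1.** *Let $\Delta\ge2$ and let $G$ have maximum degree at most $\Delta$. Then*
$$m(G)\le F(\Delta)\,\nu_s(G).$$
*Equality holds if and only if every component of $G$ is a copy of $B_\Delta$ or an isolated vertex. An induced matching of size at least $m(G)/F(\Delta)$ can be found in polynomial time.*

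So the answer to the first problem is $tF(\Delta)$, the case $\Delta=1$ being trivial.

For edge weights $\omega:E(G)\to[0,\infty)$, let $\omega(G)$ be the total weight and let $d_\omega(x)$ be the total weight of the edges at $x$. Put
$$D_G(u)=\sum_{x\in N(u)}d_\omega(x).$$

**Theorem 2.** *If $D_G(u)+D_G(v)\le\sigma$ for every edge $uv$, then $\omega(G)\le\frac58\sigma\,\nu_s(G)$. If moreover $G$ has no induced $C_5$, then $\omega(G)\le\frac12\sigma\,\nu_s(G)$.*

Both constants are best possible, as $C_5$ and $K_2$ with unit weights show.

Section 6 derives sharp bounds in terms of the matching number and the Ore-degree, and for graphs with no induced $C_5$. It also settles two conjectures of Joos, Rautenbach and Sasse [11] on regular graphs, one positively and one negatively.

### The method

Haxell and Scott [8] treat lower bounds on $\nu(G)$ for subcubic graphs as degree-weighted counts $\sum_i x_in_i(G)$. The valid weight vectors form a convex, downward closed set, and they prove the extreme inequalities using the Gallai–Edmonds decomposition. Since $m(G)=\sum_i\frac i2n_i(G)$, Theorem 1 identifies a boundary point of the corresponding set for induced matchings.

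We use no theorem from [8], because the Gallai–Edmonds theorem is not available for induced matchings. Lemma 3 reduces a weighted inequality for $G$ to inequalities for pieces attached to a maximum induced matching. The pieces are $2K_2$-free rather than hypomatchable.

These pieces, and the double count in Lemma 3, come from the local search analysis of Gotthilf and Lewenstein [7] and of Fürst, Leichter and Rautenbach [6]. We add two ingredients. The first is a tie-breaking rule that lets us evaluate each piece at *any* of its edges. The second is a structure theorem (Lemma 4) that supplies a good edge in every piece. The use of dominating cliques and blow-ups of $C_5$ in that lemma goes back to [4].

## 2. A decomposition lemma

We write $x\sim y$ if $x$ and $y$ are adjacent. For an edge $f=uv$, let $N(f)=N(u)\cup N(v)$. This set contains $u$ and $v$.

Edges $f$ and $g$ *conflict* if $g$ has an end in $N(f)$. This relation is symmetric, and every edge conflicts with itself. It is unchanged on passing to an induced subgraph that contains both edges. An induced matching is a set of pairwise non-conflicting edges. A graph is *$2K_2$-free* if every two of its edges conflict.

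Given weights $\omega$ on $E(G)$, let $c(f)$ be the total weight of the edges of $G$ that conflict with $f$.

**Lemma 3.** *There are a maximum induced matching $M$ of $G$ and pairwise edge-disjoint induced subgraphs $H_e$, for $e\in M$, with the following properties. Each $H_e$ contains $e$, is $2K_2$-free and has no isolated vertices, and*
$$2\omega(G)\le\sum_{e\in M}\ \min_{f\in E(H_e)}\bigl(c(f)+\omega(H_e)\bigr).\tag{1}$$

*Proof.* Among the maximum induced matchings, choose $M$ to minimise $\sum_{e\in M}c(e)$. Obtain $H_e$ from $G$ by deleting $\bigcup_{e'\in M\setminus\{e\}}N(e')$ and then deleting isolated vertices. This is an induced subgraph. Its edges are exactly those that conflict with no edge of $M\setminus\{e\}$, so it contains $e$.

The choice of $M$ has three consequences.

1. Every edge conflicts with some edge of $M$, since otherwise it could be added to $M$. In particular, the graphs $H_e$ are edge-disjoint.
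2. Each $H_e$ is $2K_2$-free, since two non-conflicting edges of $H_e$ could replace $e$.
3. We have $c(e)\le c(f)$ for all $f\in E(H_e)$, since $f$ could replace $e$.

An edge that conflicts with at least two edges of $M$ is counted at least twice in $\sum_{e\in M}c(e)$. An edge that conflicts with exactly one $e\in M$ is counted once in $c(e)$ and once in $\omega(H_e)$. Hence
$$2\omega(G)\le\sum_{e\in M}\bigl(c(e)+\omega(H_e)\bigr),$$
and the third consequence gives (1). ∎

## 3. The structure of the pieces

For a set or sequence $W$ of vertices, let $j_W(x)$ be the number of terms of $W$ adjacent to $x$, counted with multiplicity. We say that $W$ *dominates* $x$ if $j_W(x)\ge1$. It is *dominating* if it dominates every vertex. A vertex is *complete* to a set if it is adjacent to all its members.

In this section a *clique* has at least two vertices. A *closed 5-walk* is a sequence $(w_0,\dots,w_4)$ with $w_i\sim w_{i+1}$ for all $i$ modulo 5. Repeated vertices are allowed.

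**Lemma 4.** *Let $H$ be a nonempty $2K_2$-free graph without isolated vertices. Then at least one of the following holds.*

- **(A)** *There is a clique $K$ with $j_K(x)+j_K(y)\ge|K|$ for every edge $xy$.*
- **(B)** *$H$ is a blow-up of $C_5$.*
- **(C)** *There is a closed 5-walk $W$ such that $j_W(x)\ge2$ for every vertex $x$, and $j_W(x)\ge3$ for at least two vertices $x$.*

*If $H$ has no induced $C_5$, then (A) holds.*

*Proof.* For every edge $f$, the set $V(H)\setminus N(f)$ is independent. We use this in two forms:
$$x\notin N(f)\ \Longrightarrow\ N(x)\subseteq N(f);\tag{2}$$
$$\text{every clique has at most one vertex outside }N(f).\tag{3}$$

**Case 1: $H$ has no dominating clique.** We prove (B).

Choose a clique $K$ that dominates as many vertices as possible and, subject to this, is as large as possible. Let $y$ be an undominated vertex and let $z$ be a neighbour of $y$. Then $z\notin K$. By (3), $z$ is adjacent to all but at most one vertex of $K$. It is not complete to $K$, since then $K\cup\{z\}$ would dominate more vertices. Let $v$ be its unique non-neighbour in $K$.

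The clique $(K\setminus\{v\})\cup\{z\}$ dominates $y$, so it fails to dominate some vertex $b$ that $K$ dominates. Thus $b\not\sim z$, and $v$ is the only neighbour of $b$ in $K$. Since $v\notin N(yz)$, (2) gives $b\sim y$. Now $N(by)\cap K=\{v\}$, so $|K|=2$ by (3). Write $K=\{u,v\}$. Then $(u,z,y,b,v)$ is a closed 5-walk.

We claim that $H$ is triangle-free. By the choice of $K$, no triangle dominates all of $N(uv)$. In particular, $u$ and $v$ have no common neighbour.

Suppose $N(u)$ contains an edge $g$. Then $v\notin N(g)$, so $N(v)\subseteq N(g)$ by (2). The triangle formed by $u$ and $g$ then dominates $N(uv)$, a contradiction. So $N(u)$ is independent, and likewise $N(v)$.

Any triangle therefore consists of vertices $p\in N(u)$, $q\in N(v)$ and $w\notin N(uv)$. Then $u\notin N(qw)$ and $v\notin N(pw)$, so by (2) this triangle dominates $N(uv)$. This proves the claim.

As $H$ is triangle-free, the closed 5-walk is an induced cycle. Rename it $c_0c_1c_2c_3c_4$. Suppose a vertex has no neighbour on this cycle. By (2), each of its neighbours is adjacent to an end of every edge of the cycle, and hence to two consecutive vertices. This gives a triangle. So every vertex has a neighbour on the cycle.

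By (2), a vertex adjacent to $c_i$ is also adjacent to $c_{i+2}$ or $c_{i+3}$. Thus every vertex has exactly two neighbours on the cycle, and the sets $V_i=N(c_{i-1})\cap N(c_{i+1})$ partition $V(H)$, with $c_i\in V_i$.

Each set $V_i\cup V_{i+2}$ lies in $N(c_{i+1})$, so it is independent. For $x\in V_i$ and $x'\in V_{i+1}$, the edges $xc_{i-1}$ and $x'c_{i+2}$ can conflict only if $x\sim x'$. Hence (B) holds.

**Case 2: $H$ has a dominating clique.** Choose a smallest one, $K$, and put $r=|K|$ and $j=j_K$. We may assume that (A) fails, so
$$\text{some edge }xy\text{ has }j(x)+j(y)\le r-1.\tag{4}$$
Since $j\ge1$ everywhere, $r\ge3$.

For $v\in K$, let $A_v$ be the set of vertices whose only neighbour in $K$ is $v$. Let $A=\bigcup_{v\in K}A_v$. Each $A_v$ is nonempty by the minimality of $K$, and $A\cap K=\emptyset$ because $r\ge3$.

**Case 2a: $r\ge4$.** We derive a contradiction.

By (3), $A$ is independent. Take $xy$ as in (4). By (3), $j(x)+j(y)=r-1$, the vertices $x$ and $y$ have no common neighbour in $K$, and exactly one $v\in K$ lies outside $N(xy)$. By (2), $A_v\subseteq N(xy)$.

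Choose $a\in A_v$, and say $a\sim y$. Applying (3) to $ay$ gives $j(y)\ge r-2$. Hence $j(y)=r-2$ and $j(x)=1$. So $x\in A_u$ for some $u\ne v$, and $N(y)\cap K=K\setminus\{u,v\}$.

Since $u\notin N(ay)$, (2) gives $N(u)\subseteq N(ay)$. As $A$ is independent, the inclusions $A_v\subseteq N(xy)$ and $A_u\subseteq N(ay)$ show that $y$ is complete to $A_u\cup A_v$.

The clique $(K\setminus\{u,v\})\cup\{y\}$ is smaller than $K$, so it fails to dominate some vertex $b$. Then $b\notin A_u\cup A_v$, and therefore $N(b)\cap K=\{u,v\}$. Since $b\in N(u)\subseteq N(ay)$ and $b\not\sim y$, we have $b\sim a$. But then $N(ab)\cap K=\{u,v\}$, contradicting (3).

**Case 2b: $r=3$.** We prove that (C) holds and that $H$ has an induced $C_5$.

Write $K=\{v_1,v_2,v_3\}$ and $A_i=A_{v_i}$. Each $A_i$ is independent by (3), and $A$ contains an edge by (4). By (2),
$$\text{every edge between two of }A_1,A_2,A_3\text{ dominates the third.}\tag{5}$$

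Suppose first that a vertex in one of the three sets is complete to both of the others, say $y\in A_2$. Put
$$W=(v_1,v_2,y,v_2,v_3).$$
Then $j_W\ge2$ on $A$.

Now suppose there is no such vertex. We claim that every vertex of $A$ with a neighbour in $A$ is complete to one of the other two sets. If not, then after relabelling some $y\in A_2$ has a neighbour $z\in A_3$ and non-neighbours $a\in A_1$ and $z'\in A_3$. By (5), $a\sim z$ and $a\not\sim z'$.

By assumption, $z$ has a non-neighbour in $A_1\cup A_2$. The configuration is symmetric in $(a,A_1)$ and $(y,A_2)$, so we may take this non-neighbour to be $y'\in A_2$. Applying (5) to $az$ gives $y'\sim a$. Applying it to $ay'$ then gives $y'\sim z'$. But now $yz$ and $y'z'$ do not conflict. This proves the claim.

After relabelling, therefore, some $y\in A_2$ is complete to $A_3$. It has a non-neighbour $a\in A_1$, which is also complete to $A_3$ by (5). Choose $z\in A_3$. By the claim, $z$ is complete to $A_1$ or to $A_2$. By the symmetry between $a$ and $y$, we may assume it is complete to $A_2$. The edge $yz$ then dominates $A_2\cup A_3$, and it dominates $A_1$ by (5). Put
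$$W=(v_1,v_2,y,z,v_3).$$
Again $j_W\ge2$ on $A$.

In both situations $W$ is a closed 5-walk containing $K$. Every vertex outside $A$ has at least two neighbours in $K$. Also $j_W(v_2)\ge3$ and $j_W(v_3)\ge3$. Hence (C) holds.

Finally, suppose that in Case 2b the graph $H$ has no induced $C_5$. Let $yz$ be any edge inside $A$, say with $y\in A_2$ and $z\in A_3$. If $a\in A_1$ were adjacent to $y$ but not to $z$, then $v_1ayzv_3$ would be an induced $C_5$. By (5) and symmetry, both ends of every edge inside $A$ are therefore complete to the third set. Applying this to $yz$, and then to $ya$ for some $a\in A_1$, shows that $y$ is complete to $A_1\cup A_3$.

Thus $A\subseteq N(v_2y)$. By the minimality of $K$ there is a vertex $b\notin N(v_2y)$. Since $b\notin A$, it is adjacent to $v_1$ and $v_3$. By (2), $b\in N(v_1)\subseteq N(yz)$, so $b\sim z$. Then $bv_1v_2yz$ is an induced $C_5$, a contradiction.

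So $H$ has an induced $C_5$ in both Case 1 and Case 2b. This proves the last assertion of the lemma. ∎

## 4. Proof of Theorem 2

For an induced subgraph $H$ of $G$, define $D_H$ using only the edges of $H$. For an edge $f=uv$ of $H$, put $s_H(f)=D_H(u)+D_H(v)$.

**Lemma 5.** *Let $H$ be as in Lemma 4, with nonnegative edge weights $\omega$. Some edge $f$ has $s_H(f)\ge\frac85\omega(H)$. If (A) holds, some edge $f$ has $s_H(f)\ge2\omega(H)$.*

*Proof.* For every set or sequence $W$ of vertices,
$$\sum_{w\in W}D_H(w)=\sum_{xy\in E(H)}\omega(xy)\bigl(j_W(x)+j_W(y)\bigr).$$

In case (A), the average of $D_H$ over $K$ is therefore at least $\omega(H)$. Let $f$ join the two vertices of $K$ with the largest values of $D_H$.

In cases (B) and (C), there is a closed 5-walk $W$ with $j_W\ge2$ everywhere. (In case (B), take one vertex from each part.) Then $\sum_{w\in W}D_H(w)\ge4\omega(H)$. So the values of $s_H$ on the five edges of the walk sum to at least $8\omega(H)$. ∎

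*Proof of Theorem 2.* For edges $f=uv$ and $g=xy$, let $\beta(f,g)$ be the number of adjacent pairs in $\{u,v\}\times\{x,y\}$. Then $\beta(f,g)\ge1$ whenever $f$ and $g$ conflict. For every induced subgraph $H$ containing $f$, including $G$ itself,
$$s_H(f)=\sum_{g\in E(H)}\omega(g)\beta(f,g).$$
Hence $s_H(f)\le s_G(f)\le\sigma$. Moreover, the edges outside $H$ that conflict with $f$ have total weight at most $s_G(f)-s_H(f)$. Therefore
$$c(f)+\omega(H)\le\sigma+2\omega(H)-s_H(f).\tag{6}$$

Let $H$ be one of the graphs $H_e$ of Lemma 3, and choose $f$ by Lemma 5. Then
$$2\omega(H)-s_H(f)\le\tfrac14s_H(f)\le\tfrac14\sigma.$$
Each term on the right of (1) is thus at most $\frac54\sigma$, which gives the first assertion.

If $G$ has no induced $C_5$, then every $H_e$ satisfies (A). By Lemma 5 and (6), each term is then at most $\sigma$. ∎

## 5. Proof of Theorem 1

In this section all weights equal 1. Theorem 2 with $\sigma=2\Delta^2$ already gives $m(G)\le\frac54\Delta^2\nu_s(G)$. Odd $\Delta$ and the equality case need a finer count.

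**Lemma 6.** *Let $G$ have maximum degree at most $\Delta$, where $\Delta\ge2$. Let $H$ be a nonempty induced $2K_2$-free subgraph without isolated vertices. Then*
$$\min_{f\in E(H)}\bigl(c(f)+m(H)\bigr)\le2F(\Delta),$$
*and the inequality is strict unless $H\cong B_\Delta$.*

*Proof.* Put $k=\lfloor\Delta/2\rfloor\ge1$, so that $2F(\Delta)=2\Delta^2+2k^2$. For an edge $f=uv$ of $H$, define
$$Y_f=V(H)\setminus N_H(f),\qquad T_f=N_H(u)\cap N_H(v),\qquad \varphi(f)=\sum_{y\in Y_f}d_H(y)-\Delta|T_f|.$$
Since $|N_G(f)|\le2\Delta-|T_f|$, we have
$$c(f)=\sum_{x\in N_G(f)}d_G(x)-m\bigl(G[N_G(f)]\bigr)\le\Delta(2\Delta-|T_f|)-m\bigl(H[N_H(f)]\bigr).$$
Since $Y_f$ is independent,
$$m(H)=m\bigl(H[N_H(f)]\bigr)+\sum_{y\in Y_f}d_H(y).$$
Adding these gives
$$c(f)+m(H)\le2\Delta^2+\varphi(f).\tag{7}$$

If equality holds in (7), then $d_G(u)=d_G(v)=\Delta$, and every edge of $G[N_G(f)]$ belongs to $H$. This includes all edges at $u$ and $v$. So
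$$\text{equality in (7) implies }d_H(u)=d_H(v)=\Delta.\tag{8}$$

We now bound $\varphi$ in each case of Lemma 4.

**Case (A).** For every edge $f$ of $H$,
$$s_H(f)=2m(H)-\sum_{y\in Y_f}d_H(y)+\sum_{x\in T_f}d_H(x)\le2m(H)-\varphi(f).$$
By Lemma 5, some edge $f$ has $\varphi(f)\le0<2k^2$.

**Case (C).** Let $n=n(H)$, and let $S=\sum_{w\in W}d_H(w)=\sum_xj_W(x)$. Then $2n+2\le S\le5\Delta$. Every edge $f=uv$ satisfies
$$|Y_f|-|T_f|=n-d_H(u)-d_H(v).$$
Over the five edges of $W$, these integers sum to
$$5n-2S\le\frac S2-5\le5\Bigl(\frac\Delta2-1\Bigr).$$
Hence some edge $f$ has $|Y_f|-|T_f|\le k-1$. For this edge,
$$\varphi(f)\le\Delta(k-1)\le(2k+1)(k-1)<2k^2.$$

**Case (B).** Put $a_i=|V_i|$. Since $a_i+a_{i+2}\le\Delta\le2k+1$, any two parts of size greater than $k$ are consecutive. We may therefore label the parts so that $a_4,a_0,a_1\le k$.

Let $f$ join $V_2$ to $V_3$. Then $Y_f=V_0$ and $T_f=\emptyset$, so
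$$\varphi(f)=a_0(a_1+a_4)\le2k^2.$$
Suppose $c(f)+m(H)=2F(\Delta)$. Then $a_4=a_0=a_1=k$, and equality holds in (7). By (8), $a_1+a_3=a_2+a_4=\Delta$. Thus $H\cong B_\Delta$. ∎

*Proof of Theorem 1.* Lemmas 3 and 6 give $2m(G)\le2F(\Delta)|M|$, where $|M|=\nu_s(G)$.

Suppose equality holds. Then every $H_e$ is a copy of $B_\Delta$. These copies are edge-disjoint and have $F(\Delta)|M|=m(G)$ edges in total, so they contain every edge of $G$. They are vertex-disjoint, because $B_\Delta$ has minimum degree $2k$ and $4k>\Delta$. So $G$ has the stated form. Conversely, every graph of that form attains equality.

For the algorithm, start with $M=\emptyset$. Apply the following moves for as long as one of them produces an induced matching:

- add an edge;
- replace one edge by two edges;
- replace an edge $e$ by an edge $f$ with $c(f)<c(e)$.

There are at most $m(G)$ moves of the first two kinds. Each move of the third kind decreases the integer $\sum_{e\in M}c(e)$, which lies between $0$ and $m(G)^2$. So the process stops in polynomial time.

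The final $M$ has the three numbered properties in the proof of Lemma 3, and that proof used nothing else. Hence (1) holds for $M$, and Lemma 6 gives $|M|\ge m(G)/F(\Delta)$. ∎

## 6. Consequences

**Corollary 7.** *Let $G$ have maximum degree at most $\Delta$, where $\Delta\ge1$.*

**(a)** *We have $\nu(G)\le\frac54\Delta\,\nu_s(G)$, and the same bound holds for the fractional matching number. This is sharp when $4\mid\Delta$.*

**(b)** *If $d(u)+d(v)\le\theta$ for every edge $uv$, then $m(G)\le\frac5{16}\theta^2\nu_s(G)$. This is sharp when $4\mid\theta$.*

**(c)** *If $G$ has no induced $C_5$, then $m(G)\le\Delta^2\nu_s(G)$. This is sharp for every $\Delta$.*

**(d)** *We have $\nu_s(G)\ge\sum_{i=1}^\Delta x_in_i(G)$ for every $x$ in the polyhedron*
$$\Bigl\{x\in\mathbb R^\Delta:\ \frac{x_i}i+\frac{x_j}j\le\frac4{5\Delta j}\ \text{ for all }1\le i\le j\le\Delta\Bigr\}.$$
*For even $\Delta$, its constraint $x_\Delta\le2/(5\Delta)$ is necessary for any bound of this form.*

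*Proof.* (a) If $\omega$ is a fractional matching, then $d_\omega\le1$, so Theorem 2 applies with $\sigma=2\Delta$. When $4\mid\Delta$, the graph $B_\Delta$ has a perfect matching, of size $5\Delta/4$.

(b) With unit weights, $D_G(u)\le d(u)(\theta-d(u))\le\theta^2/4$. Apply Theorem 2 with $\sigma=\theta^2/2$. When $4\mid\theta$, equality holds for $B_{\theta/2}$.

(c) Apply the second part of Theorem 2 with unit weights and $\sigma=2\Delta^2$. Equality holds for $K_{\Delta,\Delta}$.

(d) The weights $\omega(uv)=1/\max\{d(u),d(v)\}$ form a fractional matching. By (a),
$$\sum_ix_in_i(G)=\sum_{uv\in E(G)}\Bigl(\frac{x_{d(u)}}{d(u)}+\frac{x_{d(v)}}{d(v)}\Bigr)\le\frac4{5\Delta}\,\omega(G)\le\nu_s(G).$$
For even $\Delta$, the graph $B_\Delta$ is $\Delta$-regular with $5\Delta/2$ vertices, which gives the last assertion. ∎

Part (a) improves the factor of about $1.96\Delta+1$ due to Baste, Fürst and Rautenbach [2].

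Part (b) improves the factor $0.33332\,\theta^2$ that follows for large $\theta$ from [13]. The constant $5/16$ is the one predicted by the colouring conjecture of Chen, Huang, Yu and Zhou [3].

Part (c) extends the bipartite theorem of [5]. For graphs with no induced $C_5$, the factor obtained in [6] was $\frac32\Delta^2-\Delta+\frac12$.

### Regular graphs

Joos, Rautenbach and Sasse [11, Section 3] conjectured that every $\Delta$-regular graph satisfies $\nu_s(G)\ge2n(G)/(5\Delta)$ if $\Delta$ is even, and $\nu_s(G)\ge n(G)/(2\Delta)$ if $\Delta$ is odd. They proved the case $\Delta=3$.

**Corollary 8.** *The conjecture for even $\Delta$ is true. The conjecture for odd $\Delta$ is false for every $\Delta=2k+1\ge5$. For such $\Delta$, the supremum of $n(G)/\nu_s(G)$ over $\Delta$-regular graphs lies between $5k-2$ and $5k+2$.*

*Proof.* For a $\Delta$-regular graph, Theorem 1 gives $n(G)/\nu_s(G)\le2F(\Delta)/\Delta$. This equals $5\Delta/2$ for even $\Delta$, and it is less than $5k+2$ for $\Delta=2k+1$.

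Let $\Delta=2k+1$. In $B_\Delta$, exactly $k$ vertices have degree $\Delta-1$, and the others have degree $\Delta$. Take $k+2$ disjoint copies of $B_\Delta$ and a clique on $k+2$ new vertices. Join the $i$th clique vertex to the $k$ vertices of degree $\Delta-1$ in the $i$th copy. The resulting graph $G$ is $\Delta$-regular, and $n(G)=(k+2)(5k+3)$.

An induced matching of $G$ has at most one edge inside each copy and at most one edge meeting the clique. So $\nu_s(G)\le k+3$. For $k\ge2$,
$$n(G)-2\Delta(k+3)=k^2-k>0\qquad\text{and}\qquad n(G)-(5k-2)(k+3)=12>0.$$
The first inequality refutes the conjecture, and the second gives the lower bound. ∎

**Corollary 9.** *In $\Delta$-regular graphs, a maximum induced matching can be approximated in polynomial time within the factor $F(\Delta)/(2\Delta-1)=\frac58\Delta+O(1)$.*

*Proof.* Each edge of an induced matching meets $2\Delta-1$ edges, counting itself, and no edge is met twice. So $\nu_s(G)\le m(G)/(2\Delta-1)$. Now apply Theorem 1. ∎

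The previous factor for general $\Delta$ was $0.75\Delta+0.15$ [7]. Baste, Fürst and Rautenbach [2] conjectured that $\frac58\Delta+O(1)$ is achievable for all graphs of maximum degree $\Delta$. Corollary 9 proves the regular case of that conjecture.
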